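\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,url}
\usepackage[margin=1.15in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\nul}{\mathrm{nul}}

\title[Bousfield--Kuhn functors on spheres at all heights]{Morava $E$-homology of Bousfield--Kuhn functors\\ on spheres at all heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the completed Morava $E$-homology of the Bousfield--Kuhn functor on every sphere, at every prime and every height. For an odd-dimensional sphere it is concentrated in one parity. We give generators and relations for it, and an explicit filtration whose layers are free over the rings $E_0/(p,u_1,\dots,u_{s-1})$. We also find its annihilator, associated primes and projective dimension. This extends work of Rezk and Zhu at height $2$.
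\end{abstract}

\maketitle

\section{Introduction}

In Sullivan's approach to rational homotopy theory, the homotopy groups of a simply connected space of finite type are dual to the derived indecomposables of its cochain algebra. For an odd-dimensional sphere that algebra is free, and there is nothing left to compute.

Now fix a prime $p$ and a height $n\ge1$. The $v_n$-periodic homotopy groups of a pointed space $X$ are those of a spectrum $\Phi_nX$, where $\Phi_n$ is the Bousfield--Kuhn functor \cite{Kuhn}. Arone and Mahowald proved that $\Phi_n$ turns the Goodwillie tower of an odd-dimensional sphere into a finite tower with $n+1$ layers \cite{AM}. Behrens and Rezk then showed that Sullivan's recipe holds $K(n)$-locally for such spheres, and they identified the Morava $E$-homology of the tower with a Koszul complex for the algebra $\Gamma$ of power operations \cite{BR}. The result is a spectral sequence that starts from groups $\Ext^*_\Gamma(\omega^m,\nul)$ and converges to the completed $E$-homology
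\[
E^\wedge_*(\Phi_nS^{2m+1})=\pi_*L_{K(n)}(E\wedge\Phi_nS^{2m+1}).
\]
At height $2$, Rezk showed that only $\Ext^2$ can be nonzero \cite[\S2.13]{Rezk13}, and Zhu gave a presentation of that group \cite[Theorem 1.2]{Zhu}, using an explicit modular equation. No such equation is available at a general height.

\subsection{Main results}

We carry out the computation for all $n$, $p$ and $m$. Let $E$ be the Morava $E$-theory of the Honda formal group of height $n$ over $\kappa=\overline\F_p$. Put
\[
A=E_0=W\kappa[[u_1,\dots,u_{n-1}]],\qquad u_0=p,\qquad I_s=(u_0,\dots,u_{s-1}),\qquad \mm=I_n,
\]
\[
q_s=1+p+\dots+p^{s-1},\qquad N_s=(p^s-1)(p^{s+1}-1)\cdots(p^{n-1}-1),
\]
so that $N_n=1$.

Let $R_n$ be the finite $A$-algebra classifying factorizations $[p]=f_n\circ\dots\circ f_1$ of the $p$-series into isogenies of degree $p$. Let $R_{n,i}\subset R_n$ be the subring of functions that depend on $f_i$ and $f_{i+1}$ only through their composite. Precise definitions are in Section \ref{sec:koszul}. Write
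\[
b_i=f_i'(0),\qquad e_i=b_1\cdots b_i,\qquad e_0=1.
\]

We need two combinatorial notions. For $1\le s\le n$, $k=n-s$ and $r\in\Z$, let $X^s(r)$ be the set of monomials $e_1^{a_1}\cdots e_k^{a_k}$ with $1\le a_i\le p^{n-i}$ for $i<k$, with $0\le a_k<p^s$, and with
\begin{equation}\label{eq:X}
a_i+pa_{i+1}+\dots+p^{k-i}a_k\not\equiv p^{k-i}r \pmod{p^{n-i}}\qquad(1\le i\le k).
\end{equation}
This set has $N_s$ elements and depends only on $r$ modulo $p^s$. In particular $X^n(r)=\{1\}$. Next, call a sequence $(m_1,\dots,m_s)$ of length $1\le s\le n$ \emph{admissible for $m$} if
\[
m=m_0>m_1>\dots>m_s\ge0\qquad\text{and}\qquad m_i\equiv m_{i+1}\pmod{p^i}\quad(0\le i<s).
\]
We order these sequences lexicographically, each one preceding its extensions.

\begin{thm}\label{thm:main}
Let $p$ be any prime, $n\ge1$ and $m\ge0$. Write $B_m=E^\wedge_{n+1}(\Phi_nS^{2m+1})$.
\begin{enumerate}[\rm(i)]
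\item The group $E^\wedge_n(\Phi_nS^{2m+1})$ is zero.

\item There is an isomorphism of $A$-modules
\[
B_m\cong R_n\big/\big(R_{n,1}+\dots+R_{n,n-1}+b_n^mR_n\big).
\]
More explicitly, $R_n/\sum_iR_{n,i}$ is free on the $p^{\binom n2}$ monomials $e_1^{a_1}\cdots e_{n-1}^{a_{n-1}}$ with $1\le a_i\le p^{n-i}$. The module $B_m$ is its quotient by the $p^{\binom{n-1}2}q_n$ relations $yb_n^m=0$, where $y$ runs through the set of monomials $Y^0_{n-1}$ defined in \eqref{eq:Y}.

\item The module $B_m$ has a finite decreasing filtration indexed by the sequences admissible for $m$. The layer at $(m_1,\dots,m_s)$ is a free $A/I_s$-module of rank $N_s$, with basis
\[
x\cdot b_{n-s+1}^{m_s}\cdots b_{n-1}^{m_2}\,b_n^{m_1},\qquad x\in X^s(m_s).
\]

\item We have $B_0=0$ and $B_1\cong(A/p)^{N_1}$. For $m\ge1$ we have $pB_m\cong B_{m-1}$, the annihilator of $B_m$ is exactly $(p^m)$, and $B_m$ is a quotient of
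\[
(A/p^m)^{N_1}\oplus(A/p^{m-1})^{p^{\binom n2}-N_1}.
\]

\item Let $m\ge1$, and let $h\le n$ be maximal with $q_h\le m$. Then $B_m$ has projective dimension $h$, and its associated primes are $I_1,\dots,I_h$. If $m\ge q_n$, the presentation in {\rm(ii)} is minimal, and the $i$th module in the minimal free resolution of $B_m$ has rank $p^{\binom{n-i}2}\binom ni_p$.
\end{enumerate}
\end{thm}

Here $\binom ni_p$ is the Gaussian binomial coefficient. By periodicity the theorem covers every degree. It also settles the remaining spheres.

\begin{cor}\label{cor:even}
For every $p$, $n$ and $m\ge1$,
\[
E^\wedge_n(\Phi_nS^{2m})\cong B_{m-1}\qquad\text{and}\qquad E^\wedge_{n+1}(\Phi_nS^{2m})\cong B_{2m-1}.
\]
\end{cor}

\begin{cor}\label{cor:more}
\begin{enumerate}[\rm(i)]
\item For $m\geq1$, the identity map of $\Phi_nS^{2m+1}$ is not killed by $p^{m-1}$. If $p$ is odd, its order is exactly $p^m$.
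\item Suppose given fiber sequences $Z_{i-1}\to Z_i\to S^{2l_i+1}$ for $1\le i\le r$, with $Z_0=*$. Then $E^\wedge_n(\Phi_nZ_r)=0$, and $E^\wedge_{n+1}(\Phi_nZ_r)$ has a filtration with layers $B_{l_1},\dots,B_{l_r}$. This applies to the groups $SU(r+1)$ and $Sp(r)$.
\end{enumerate}
\end{cor}

\begin{ex}
The number of layers of type $(A/I_s)^{N_s}$ in $B_m$ is the coefficient of $t^m$ in
\[
\frac1{1-t}\prod_{i=0}^{s-1}\frac{t^{p^i}}{1-t^{p^i}}.
\]
Take $n=3$ and $p=2$, so that $N_1=N_2=3$. The numbers of layers and the projective dimensions are as follows.
\[
\begin{array}{c|cccccccc}
m&1&2&3&4&5&6&7&8\\\hline
(A/2)^3&1&2&3&4&5&6&7&8\\
(A/(2,u_1))^3&0&0&1&2&4&6&9&12\\
\kappa&0&0&0&0&0&0&1&2\\\hline
\text{projective dimension}&1&1&2&2&2&2&3&3
\end{array}
\]
The module $E^\wedge_0(\Phi_3S^3)$ is free over $A/2$ on $e_1e_2$, $e_1^3e_2$ and $e_1^4e_2$. For $m\ge7$ the minimal resolution of $B_m$ has the form $0\to A\to A^7\to A^{14}\to A^8$.
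\end{ex}

\begin{rmk}
The coefficients of the relations in (ii) are the coordinates of $yb_n^m$ in the stated basis. They are determined by the formal group law, but we have no closed formula for them like the one Zhu gives for $n=2$. We also do not determine the ranks in the minimal resolution for $1<m<q_n$, nor the action of the Morava stabilizer group.
\end{rmk}

\subsection{A comparison to earlier work}

For $n=1$ the theorem says that $B_m\cong W\kappa/p^m$, which is classical (see \cite{Bo99,Bo05} and \cite[\S1.2]{Zhu}).

For $n=2$, up to the choice of a coordinate, $R_2$ is the ring $A_1$ of \cite{Zhu}, the subring $R_{2,1}$ is $A_0$, and $b_1,b_2$ are the elements $b,b'$. Part (ii) becomes $B_m\cong A_1/(A_0+b'^mA_1)$, which is the module that Zhu presents. Since $N_1=p-1$, part (iv) contains part (i) of his theorem. The case $m=1$ is also due to Wang \cite{Wang}. As a check on (iii), take $p=m=2$. Zhu's presentation is
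\[
B_2=\langle x_1,x_2\mid 4x_1=2x_2=0,\ u_1x_2=2x_1\rangle .
\]
Here $x_2$ generates a copy of $A/2$ with quotient $A/2$, and these are the layers at the sequences $(1)$ and $(0)$.

Part (i) is the expected continuation of the pattern that Rezk found at heights $1$ and $2$. To prove it, we place the Koszul complex in a family of complexes over the rings $A/I_s$, relate consecutive members by two short exact sequences, and induct downward on $s$. Three earlier ideas should be credited here.
\begin{itemize}
\item The description of Koszul complexes by flags of subgroups goes back to Ando, Hopkins and Strickland; see \cite[\S14]{St97}, \cite{Rezk12a} and \cite[\S10]{BR}.
\item Our sequence \eqref{eq:E} is an algebraic analogue of the EHP cofiber sequences of Steinberg summands, due to Kuhn and Takayasu; see \cite[Chapter 2]{Behrens}.
\item Senger and Sukarto construct power operations modulo $p,\dots,u_{s-1}$ and show that the additive ones form a Koszul algebra, with a Koszul complex of length $n-s+1$ \cite{SSa}. They use cofiber sequences relating different values of $s$ to prove, inductively, a vanishing theorem for Tor groups that arise from configuration spaces \cite{SSb}. Our complexes have the same lengths and our induction has the same general shape. We expect the two constructions to be closely related, but we do not use their results.
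\end{itemize}

\section{Koszul complexes and chains of isogenies}\label{sec:koszul}

Choose a Lubin--Tate formal group law $F_{\mathbf u}$ with coefficients in $\Z_p[[u_1,\dots,u_{n-1}]]$ such that
\[
[p](x)\equiv x^{p^n}\bmod\mm,\qquad [p](x)\equiv u_sx^{p^s}\bmod(I_s,x^{p^s+1})\quad(0\le s<n).
\]
Our base rings $R$ are complete Noetherian local $A$-algebras with residue field $\kappa$. For $\mathbf v\in\mm_R^{n-1}$, let $F_{\mathbf v}$ be the specialization of $F_{\mathbf u}$. An \emph{isogeny of degree $p^k$} will always mean a homomorphism $f\colon F_{\mathbf v}\to F_{\mathbf v'}$ with $f(x)\equiv x^{p^k}\bmod\mm_R$. For instance, $[p]$ is an isogeny of degree $p^n$. We use the following facts from \cite{LT,St97}.
\begin{itemize}
\item An isogeny of degree $1$ is an identity map.
\item Each finite subgroup of $F_{\mathbf v}$ is the kernel of a unique isogeny. If $\ker f\subset\ker g$, then $g=\psi\circ f$ for a unique isogeny $\psi$.
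\item Subgroups of order $p^k$ of $F_{\mathbf u}$ are classified by a finite free $A$-algebra $A_k$. If $K$ is an algebraic closure of the fraction field of $A$, then $A_k\otimes_AK$ is the ring of functions on the set of subgroups of order $p^k$ in $(\Z/p^\infty)^n$.
\end{itemize}

\begin{lem}\label{lem:frob}
Let $f$ be an isogeny of degree $p^k$ over a base ring in which $p=0$. If the coefficients of $x,x^p,\dots,x^{p^{s-1}}$ in $f$ vanish, then $f$ is a power series in $x^{p^s}$. If moreover $s=k$, then $f(x)=x^{p^k}$.
\end{lem}

\begin{proof}
In characteristic $p$, a homomorphism with zero derivative factors through Frobenius. As $F_{\mathbf u}$ is defined over $\Z_p[[\mathbf u]]$, Frobenius is the isogeny $x^p\colon F_{\mathbf v}\to F_{\mathbf v^p}$. Iterating gives $f(x)=\tilde f(x^{p^s})$ for an isogeny $\tilde f$ of degree $p^{k-s}$. If $s=k$, then $\tilde f$ is the identity.
\end{proof}

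The algebra of additive power operations is $\Gamma=\bigoplus_k\Hom_A(A_k,A)$. A $\Gamma$-module is an $A$-module equipped with compatible pullback maps along isogenies \cite{Rezk09}. We need two modules of rank one. The module $\omega=\widetilde E^0S^2$ consists of the invariant $1$-forms, and an isogeny $f$ acts on it by $f'(0)$. On the module $\nul$, every isogeny of degree greater than $1$ acts by zero.

Let $T_k$ be the ring classifying chains $(f_1,\dots,f_k)$ of composable isogenies of degree $p$ that start at $F_{\mathbf u}$. It is a $k$-fold tensor power of $A_1$. For $0<i<k$, let $T_{k,i}$ classify the chains in which $f_i$ and $f_{i+1}$ are replaced by one isogeny of degree $p^2$. Composition gives maps $T_{k,i}\to T_k$, and we put
\[
D_k=\operatorname{coker}\Big(\bigoplus_{0<i<k}T_{k,i}\to T_k\Big).
\]
All $A$-module structures come from the source of the chain. We write $b_i=f_i'(0)$ and $e_i=b_1\cdots b_i$. The composite $f_k\circ\dots\circ f_1$ makes $D_k$ an $A_k$-module.

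\begin{prop}[Rezk]\label{prop:rezk}
Each $D_k$ is a finite free $A$-module, and $\Ext^*_\Gamma(\omega^m,\nul)$ is the cohomology of the complex
\[
C(m)\colon\quad D_0\xrightarrow{d_m}D_1\xrightarrow{d_m}D_2\to\cdots,\qquad d_m(z)=z\,b_{k+1}^m\quad(z\in D_k).
\]
\end{prop}

This is the Koszul property of $\Gamma$ \cite{Rezk12b}, in the form given in \cite[\S7.3, Proposition 7.4]{Rezk13}; see also \cite[\S2]{BR} and \cite[\S2]{Zhu}. We have dropped signs that do not affect the cohomology.

\subsection{Restriction to the $p$-torsion}

Let $S_k=A_k/J_k$ classify the subgroups of order $p^k$ contained in $\ker[p]$. It is zero for $k>n$. Put $R_k=T_k\otimes_{A_k}S_k$, and let $R_{k,i}$ be the image of $T_{k,i}$ in $R_k$. Forgetting $f_{k+1}$ gives a ring map $R_k\to R_{k+1}$, which we omit from the notation. The map $R_{n-1}\to R_n$ is an isomorphism, since the last factor of $[p]$ is determined by the others.

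\begin{lem}\label{lem:rank}
We have $D_k=R_k/\sum_{0<i<k}R_{k,i}$, and
\[
\sum_k\operatorname{rank}_A(D_k)\,t^k=\sum_kp^{\binom k2}\binom nk_pt^k=\prod_{i=0}^{n-1}(1+p^it).
\]
\end{lem}

\begin{proof}
For $k\ge1$, the module $D_k\otimes_AK$ is a sum over the subgroups $H\subset(\Z/p^\infty)^n$ of order $p^k$. The summand at $H$ is the space of functions on maximal chains of subgroups of $H$, modulo the functions independent of some intermediate term. This is the reduced cohomology $\widetilde H^{k-2}$ of the poset of proper nonzero subgroups of $H$.

If $pH\ne0$, the inclusions $L\subset L+pH\supset pH$ contract this poset. If $pH=0$, the poset is the Tits building of $H$, and the cohomology has dimension $p^{\binom k2}$ by the Solomon--Tits theorem. This gives the ranks; the product formula is the $q$-binomial theorem. It also shows that $J_k$ kills $D_k\otimes_AK$. Since $D_k$ is free over $A$, we get $J_kD_k=0$.
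\end{proof}

\subsection{Reduction modulo $I_s$}

Over $S_k$ we have $[p]=\psi_k\circ\varphi_k$, where $\varphi_k$ is the universal isogeny and $\psi_k$ has degree $p^{n-k}$. Note that $e_k=\varphi_k'(0)$ comes from $S_k$. Let $w_{k,s}\in S_k$ be the coefficient of $x^{p^s}$ in $\psi_k$. For $0\le s\le n$ define
\[
A^s=A/I_s,\qquad S^s_k=S_k/(w_{k,0},\dots,w_{k,s-1}),\qquad R^s_k=R_k\otimes_{S_k}S^s_k,\qquad D^s_k=D_k\otimes_{S_k}S^s_k.
\]
Comparing linear terms gives $p=w_{k,0}e_k$. By Lemma \ref{lem:frob}, $\psi_k$ is therefore a power series in $x^{p^s}$ over $S^s_k$. So $I_s$ maps to zero in $S^s_k$, and for $s<n$
\begin{equation}\label{eq:us}
u_s=w_{k,s}\,e_k^{p^s}\quad\text{in }S^s_k.
\end{equation}
The same lemma gives
\begin{equation}\label{eq:top}
w_{k,s}=1\ \text{ in }S^s_k\ \text{ if }k+s=n,\qquad\text{hence}\qquad S^s_k=0\ \text{ if }k+s>n.
\end{equation}

Over $R_{k+1}$ we have $\psi_k=\psi_{k+1}\circ f_{k+1}$. Hence $R_k\to R_{k+1}$ descends to $R^s_k\to R^s_{k+1}$, and
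\begin{equation}\label{eq:wb}
w_{k,s}=w_{k+1,s}\,b_{k+1}^{p^s}\quad\text{in }R^s_{k+1}.
\end{equation}
Thus $d_m$ descends to the modules $D^s_k$. We obtain complexes of $A^s$-modules
\[
C^s(m)\colon\quad D^s_0\xrightarrow{d_m}D^s_1\xrightarrow{d_m}\cdots\xrightarrow{d_m}D^s_{n-s}.
\]
At the two extremes, $C^0(m)=C(m)$, and $C^n(m)$ is $\kappa$ in degree $0$.

\begin{lem}\label{lem:free}
Each $D^s_k$ is finite free over $A^s$. For $s<n$, the elements $e_k$ and $w_{k,s}$ act injectively on $D^s_k$, and $D^s_k/e_k$ is free over $A^{s+1}$.
\end{lem}

\begin{proof}
We induct on $s$, starting from Proposition \ref{prop:rezk}. Suppose that $D^s_k$ is free and $s<n$. By \eqref{eq:us}, both elements divide $u_s$, so they act injectively. Their cokernels are killed by $u_s$ and have projective dimension at most $1$ over $A^s$. By the Auslander--Buchsbaum formula, these cokernels are zero or have depth $n-s-1$. They are therefore free over the regular local ring $A^{s+1}$, which has dimension $n-s-1$. One of them is $D^s_k/w_{k,s}=D^{s+1}_k$.
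\end{proof}

\section{Computing with the Koszul complexes}\label{sec:compute}

\subsection{Two short exact sequences}

In this subsection $0\le s<n$. By \eqref{eq:wb} and the identity $e_{k+1}=e_kb_{k+1}$, multiplication by $e_k$ and by $w_{k,s}$ in degree $k$ defines chain maps
\[
e\colon C^s(m-1)\to C^s(m),\qquad w\colon C^s(m+p^s)\to C^s(m).
\]
Both are injective by Lemma \ref{lem:free}. The cokernel of $w$ is $C^{s+1}(m)$ by definition. Our first task is to find the cokernel of $e$.

Since $b_i$ divides $p$ in $R_k$, Lemma \ref{lem:frob} shows that $f_i(x)\equiv x^p\bmod b_i$. So over $R_k$ we may write
\begin{equation}\label{eq:fi}
f_i(x)=x^p+b_i\,g_i(x),\qquad g_i(x)=x+O(x^2).
\end{equation}

\begin{prop}\label{prop:eta}
For all $k\ge0$, the formula $\eta(z)=d_0(e_kz)$ defines an isomorphism
\[
\eta\colon D^{s+1}_k\longrightarrow D^s_{k+1}/e_{k+1}.
\]
Moreover, $\displaystyle P_s(t):=\sum_k\operatorname{rank}_{A^s}(D^s_k)\,t^k=\prod_{i=s}^{n-1}(1+p^it)$.
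\end{prop}

\begin{proof}
The map is well defined, because $e_kw_{k,s}=e_{k+1}w_{k+1,s}b_{k+1}^{p^s-1}$ by \eqref{eq:wb}.

For surjectivity we may assume $k<n$. Write $R=R_{k+1}$. Let $R_{(i)}=R_{k+1,i}$ for $1\le i\le k$, and let $R_{(k+1)}$ be the image of $R_k$. We claim that
\begin{equation}\label{eq:span}
R=R_{(i)}+b_iR\qquad(1\le i\le k+1).
\end{equation}
A point of $R/b_i$ is a chain with $f_i(x)=x^p$. For $i\le k$, such a chain is determined by $f_{i+1}\circ f_i$ together with the $f_j$ for $j\ne i,i+1$. For $i=k+1$, it is determined by $f_1,\dots,f_k$. In either case an $A$-algebra map $R/b_i\to\kappa[\epsilon]$ is determined by its restriction to $R_{(i)}$. So $R_{(i)}\to R/b_i$ is a map of complete local $A$-algebras that is surjective on relative cotangent spaces, and hence is surjective. This proves \eqref{eq:span}.

Multiplying \eqref{eq:span} by $e_{i-1}$ gives $e_{i-1}R=e_{i-1}R_{(i)}+e_iR$, and $e_{i-1}\in R_{(i)}$. Applying this for $i=1,\dots,k+1$ in turn, we find
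\[
R=R_{(1)}+\dots+R_{(k)}+e_kR_{(k+1)}+e_{k+1}R.
\]
Thus $\eta$ is surjective.

For injectivity we count ranks. By \eqref{eq:us} and Lemma \ref{lem:free}, the chain
\begin{equation}\label{eq:chain}
D^s_k\supset e_kD^s_k\supset\dots\supset e_k^{p^s}D^s_k\supset u_sD^s_k
\end{equation}
has $p^s$ layers isomorphic to $D^s_k/e_k$, followed by one layer isomorphic to $D^{s+1}_k$. All of these are free over $A^{s+1}$, and $D^s_0/e_0=0$. The surjectivity of $\eta$ therefore gives the coefficientwise inequality
\[
P_s(t)\le(1+p^st)\,P_{s+1}(t)
\]
for every $s<n$. But $P_n=1$, and $P_0=\prod_{i=0}^{n-1}(1+p^it)$ by Lemma \ref{lem:rank}. So all these inequalities are equalities. Each $\eta$ is then a surjection of free modules of equal rank, hence an isomorphism.
\end{proof}

The chain \eqref{eq:chain} also yields bases. Put $Y^s_0=\{1\}$, put $Y^s_k=\emptyset$ if $k+s>n$, and otherwise define
\begin{equation}\label{eq:Y}
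Y^s_k=\bigcup_{0\le j<p^s}e_k^{\,j}e_{k-1}Y^{s+1}_{k-1}\ \cup\ e_k^{p^s}Y^{s+1}_k .
\end{equation}
By Proposition \ref{prop:eta}, Nakayama's lemma and downward induction on $s$, the set $Y^s_k$ is an $A^s$-basis of $D^s_k$. Unwinding the recursion gives
\begin{equation}\label{eq:Yn}
Y^0_n=\{e_1^{a_1}\cdots e_{n-1}^{a_{n-1}}:1\le a_i\le p^{n-i}\}.
\end{equation}

\begin{prop}\label{prop:seq}
There are short exact sequences of complexes
\begin{align}
0\to C^s(m+p^s)\xrightarrow{\,w\,}C^s(m)\to C^{s+1}(m)\to0&\qquad(m\ge0),\label{eq:W}\\
0\to C^s(m-1)\xrightarrow{\,e\,}C^s(m)\to C^{s+1}(pm-1)[-1]\to0&\qquad(m\ge1).\label{eq:E}
\end{align}
Furthermore, $we\colon C^s(p^s-1)\to C^s(0)$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
We have already seen \eqref{eq:W}. For \eqref{eq:E} we show that $d_m\eta=-\eta\,d_{pm-1}$.

Work in $R_{k+2}$, and write $b=b_{k+1}$ and $b'=b_{k+2}$. Since $bb'$ divides $p$, formula \eqref{eq:fi} gives
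\[
f_{k+2}(f_{k+1}(x))\equiv x^{p^2}+b^p\,g_{k+1}(x)^p+b'\,g_{k+2}(x^p)\pmod{bb'}.
\]
Let $c$ be the coefficient of $x^p$ on the left. Then $c\in R_{k+2,k+1}$ and $c\equiv b^p+b'$. For $m\ge1$ it follows that $c^m\equiv b^{pm}+b'^m\pmod{bb'}$. Hence, for $z\in R_k$,
\[
d_m\eta(z)+\eta\,d_{pm-1}(z)=e_kz\,(b'^m+b^{pm})\equiv e_kz\,c^m\pmod{e_{k+2}}.
\]
The last element lies in $R_{k+2,k+1}$, so it vanishes in $D^s_{k+2}$. This proves \eqref{eq:E}.

The map $we$ is injective. Its cokernel $M$ has terms $M^k=D^s_k/e_kw_{k,s}$ and differential $d_0$. Let $L^k=e_kM^k$. Multiplication by $e_k$ identifies $D^{s+1}_k$ with $L^k$, and the composite
\[
L^k\subset M^k\xrightarrow{d_0}M^{k+1}\to M^{k+1}/L^{k+1}
\]
is then the isomorphism $\eta$. So $d_0$ is injective on $L^k$, and $M^{k+1}=L^{k+1}\oplus d_0L^k$. Since also $M^0=L^0$, the complex $M$ is acyclic.
\end{proof}

\subsection{The lower cohomology}

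Write $B^s(m)=H^{n-s}C^s(m)$ for the top cohomology.

\begin{prop}\label{prop:vanish}
Let $0\le s\le n$ and $m\ge0$. Then $H^kC^s(m)=0$ for $k\ne n-s$. If $m<p^s$, then $B^s(m)$ is a free $A^s$-module of rank $N_s$, where $N_0=0$.
\end{prop}

\begin{proof}
The case $s=n$ is clear. Let $s<n$, and assume the statement for $s+1$. Put
\[
\overline H^k(m)=H^k\big(C^s(m)\otimes_{A^s}\kappa\big).
\]
Suppose $1\le m<p^s$. Then $pm-1<p^{s+1}$. By \eqref{eq:E} and the inductive hypothesis, the cone of $e\colon C^s(m-1)\to C^s(m)$ is quasi-isomorphic to a free $A^{s+1}$-module placed in degree $n-s$. Such a module has projective dimension at most $1$ over $A^s$. The derived tensor product of the cone with $\kappa$ therefore has no cohomology below degree $n-s-1$. So $e$ is injective on $\overline H^k$ for $k<n-s$.

For such $k$, the last part of Proposition \ref{prop:seq} now gives a chain of injections
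\[
\overline H^k(0)\xrightarrow{e}\overline H^k(1)\xrightarrow{e}\cdots\xrightarrow{e}\overline H^k(p^s-1)\xrightarrow[\cong]{we}\overline H^k(0).
\]
By \eqref{eq:us} the composite is multiplication by $u_s$, which is zero on a $\kappa$-vector space. Hence every group in the chain vanishes.

Thus, for $m<p^s$, the complex $C^s(m)$ of finite free $A^s$-modules is exact modulo the maximal ideal below its top degree. Its minimal model is a single free module in degree $n-s$. The rank of that module is $|P_s(-1)|=N_s$.

Finally, \eqref{eq:W} gives exact sequences
\[
H^{k-1}C^{s+1}(m)\to H^kC^s(m+p^s)\to H^kC^s(m).
\]
The left-hand term is zero for $k<n-s$. The vanishing for all $m$ follows by induction on $m$.
\end{proof}

\subsection{The top cohomology}

Let $s<n$ and $k=n-s$. Propositions \ref{prop:seq} and \ref{prop:vanish} give short exact sequences
\begin{gather}
0\to B^{s+1}(m)\xrightarrow{\ b_k^m\ }B^s(m+p^s)\to B^s(m)\to0,\label{eq:BW}\\
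0\to B^s(m-1)\xrightarrow{\ e_k\ }B^s(m)\to B^{s+1}(pm-1)\to0.\label{eq:BE}
\end{gather}
Recall from \eqref{eq:top} that $w_{k,s}=1$ in this degree. So the surjection in \eqref{eq:BW} is induced by the identity of $D^s_k$, and the connecting map is $z\mapsto zb_k^m$, as labeled. The surjection in \eqref{eq:BE} sends $e_{k-1}z$ to $z$, for $z\in R_{k-1}$.

\begin{prop}\label{prop:basis}
For $1\le s\le n$ and $0\le r<p^s$, the set $X^s(r)$ is an $A^s$-basis of $B^s(r)$.
\end{prop}

\begin{proof}
We induct downward on $s$, the case $s=n$ being clear. Let $s<n$ and $k=n-s$. For $t\in\Z$, let $\bar t\in[0,p^s)$ be its residue, and put $L(t)=B^s(\bar t)$.

Multiplication by $e_k$ induces injections $L(t-1)\to L(t)$. If $\bar t=0$, this map is $we$, and so is an isomorphism. Otherwise its cokernel is $B^{s+1}(p\bar t-1)$, by \eqref{eq:BE}. The composite of $p^s$ consecutive maps is $u_s$.

Filter $L(r)/u_s$ by the images of $L(r-j)$ for $0\le j\le p^s$. By induction, $L(r)/u_s$ is spanned by
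\[
\bigcup_{0\le j<p^s,\ j\ne r}e_k^{\,j}\,e_{k-1}\,X^{s+1}\big(p(r-j)-1\big).
\]
This set is $X^s(r)$. Indeed, $j\ne r$ is condition \eqref{eq:X} for $i=k$. For $i<k$, the condition defining $X^{s+1}(p(r-j)-1)$ reads
\[
a_i+\dots+p^{k-1-i}(a_{k-1}-1)\not\equiv p^{k-1-i}\big(p(r-j)-1\big)\pmod{p^{n-i}},
\]
which is \eqref{eq:X} with $a_k=j$. By Nakayama's lemma, these $N_s$ elements generate $B^s(r)$. As that module is free of rank $N_s$, they form a basis.
\end{proof}

\begin{prop}\label{prop:filt}
Let $0\le s\le n$. Consider the sequences $m=m_s>m_{s+1}>\dots>m_t\ge0$ with $\max(s,1)\le t\le n$ and $m_i\equiv m_{i+1}\pmod{p^i}$, ordered lexicographically as before. The module $B^s(m)$ has a decreasing filtration indexed by these sequences. The layer at $(m_s,\dots,m_t)$ is free over $A^t$, with basis
\[
X^t(m_t)\cdot b_{n-t+1}^{m_t}\cdots b_{n-s}^{m_{s+1}}.
\]
\end{prop}

\begin{proof}
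This is clear for $s=n$. Let $s<n$, and let $r$ be the residue of $m$ modulo $p^s$. Filter $B^s(m)$ by the kernels of the surjections
\[
B^s(m)\to B^s(m-p^s)\to\dots\to B^s(r).
\]
The top layer is $B^s(r)$. It is zero if $s=0$, and otherwise it has basis $X^s(r)=X^s(m)$ by Proposition \ref{prop:basis}. By \eqref{eq:BW}, the subsequent layers are $B^{s+1}(m')$ for $m'=r,r+p^s,\dots,m-p^s$, included by multiplication by $b_{n-s}^{m'}$. Refine these layers by downward induction on $s$.
\end{proof}

The last proposition of this section shows that the Koszul complex is minimal when $m$ is large.

\begin{prop}\label{prop:minimal}
For $1\le k\le n$ we have $b_k^{q_n}\in\mm R_k$.
\end{prop}

\begin{proof}
Work over $\overline R=R_k/\mm R_k$, where $[p](x)=x^{p^n}$. Let $\varphi_i=f_i\circ\dots\circ f_1$, with $\varphi_0(x)=x$. The series $\theta_i=\varphi_i/\varphi_{i-1}$ has Weierstrass degree $p^i-p^{i-1}$. Hence
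\[
R'=\overline R[[x_1,\dots,x_k]]\big/\big(\theta_1(x_1),\dots,\theta_k(x_k)\big)
\]
is a nonzero finite free $\overline R$-algebra. It suffices to show that $b_k^{q_n}=0$ in $R'$.

Put $\nn=(x_1,\dots,x_k)$. Each $\theta_i$ divides $[p](x)/x=x^{p^n-1}$. So $x_i^{p^n-1}=0$ for all $i$, and $\nn^{k(p^n-1)}=0$.

By \eqref{eq:fi}, the equation $\theta_i(x_i)=0$ says that $b_i$ is a unit multiple of $\varphi_{i-1}(x_i)^{p-1}$. We also have $\varphi_i=\varphi_{i-1}^p+b_i\,g_i(\varphi_{i-1})$. Induction on $i$ now gives
\[
b_i\in\nn^{p^{i-1}(p-1)}\qquad\text{and}\qquad\varphi_i(\nn)\subset\nn^{p^i}.
\]
Thus $b_k^{q_n}\in\nn^{p^{k-1}(p^n-1)}$. This ideal is zero because $p^{k-1}\ge k$.
\end{proof}

\section{Proofs of Theorem \ref{thm:main} and its corollaries}

The topological input is \cite[Theorem 9.1 and Corollary 9.2]{BR}. For $q=2m+1$, it says that the Goodwillie tower $\{P_{p^k}(S^q)\}_{0\le k\le n}$ gives a spectral sequence of $E_*$-modules
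\[
E_2^{k,t}=\Ext^k_{\Delta^q}\big(\widetilde E^q(S^q),\overline E_t\big)\ \Longrightarrow\ E^\wedge_{q+t-k}(\Phi_nS^q).
\]
Here $\Delta^q$ is the algebra of power operations on indecomposables in degree $q$, and $\overline E_t$ is $E_t$ with the trivial action. Behrens and Rezk work over $\F_{p^n}$. Since the $E_1$-term is finite free, we may extend scalars to $\kappa$.

Suspension and periodicity identify $\Delta^q$ with $\Gamma$ \cite[\S2]{BR}, and $\widetilde E^q(S^q)$ with $\widetilde E^0(S^{2m})=\omega^m$. So $E_2^{k,t}$ is zero for odd $t$, and is $\Ext^k_\Gamma(\omega^m,\nul)=H^kC(m)$ for even $t$; compare \cite[\S2.13]{Rezk13} and \cite[\S4]{Zhu}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:vanish} with $s=0$, the spectral sequence is concentrated on the line $k=n$. This proves (i), and shows that
\[
B_m\cong B^0(m)=D_n/d_mD_{n-1}.
\]
Part (ii) follows from Lemma \ref{lem:rank}, the isomorphism $R_{n-1}\cong R_n$, and the bases \eqref{eq:Y} and \eqref{eq:Yn}. Part (iii) is Proposition \ref{prop:filt} with $s=0$.

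For (iv), the descriptions of $B_0$ and $B_1$ are cases of (iii). We have $e_n=p$ by \eqref{eq:us} and \eqref{eq:top}. So \eqref{eq:BE} says that multiplication by $p$ on $D_n$ induces an injection $B_{m-1}\to B_m$. Its image is $pB_m$. It follows that $p^mB_m=0$ and $p^{m-1}B_m\cong B_1$.

If $a\in A$ kills $B_m$, then it kills $B_1$, so $a=pa'$ for some $a'$. Then $a'$ kills $pB_m\cong B_{m-1}$. By induction $a\in(p^m)$.

The surjection $D_n/p\to B_1$ splits, as $B_1$ is free over $A/p$. Hence $D_n$ has a basis in which $p^{\binom n2}-N_1$ elements map to zero in $B_1$. In $B_m$ these elements are killed by $p^{m-1}$. This finishes (iv).

For (v), a sequence of length $s\le n$ admissible for $m$ exists exactly when $m\ge q_s$. By (iii), the projective dimension of $B_m$ is at most $h$, and its associated primes are among $I_1,\dots,I_h$. Conversely, let $1\le s\le h$. The sequences \eqref{eq:BE} and \eqref{eq:BW} give injections
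\[
B^s(0)\hookrightarrow B^s(m-q_s)\hookrightarrow B^{s-1}(m-q_{s-1})\hookrightarrow\dots\hookrightarrow B^0(m),
\]
the first being an equality when $s=n$. Since $B^s(0)$ is a nonzero free $A/I_s$-module, $I_s$ is an associated prime. Localizing at $I_h$ and applying the Auslander--Buchsbaum formula shows that the projective dimension is at least $h$.

Finally, $C(m)$ is a free resolution of $B_m$, with $D_{n-i}$ in homological degree $i$. If $m\ge q_n$, its differentials vanish modulo $\mm$ by Proposition \ref{prop:minimal}, so it is minimal. Its ranks are given by Lemma \ref{lem:rank}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:even}]
The functor $\Phi_n$ preserves fiber sequences. Apply it to the $p$-local EHP sequence
\[
\Omega^2S^{4m-1}\xrightarrow{P}S^{2m-1}\to\Omega S^{2m}\to\Omega S^{4m-1}.
\]
By Theorem \ref{thm:main}(i), it suffices to show that $P$ induces zero on $E^\wedge_*\Phi_n$. For odd $p$ this follows from Serre's splitting $\Omega S^{2m}\simeq S^{2m-1}\times\Omega S^{4m-1}$. For $m=1$ the target is zero.

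Let $p=2$ and $m\geq2$. By \cite[Lemma 2.1.2 and the rest of \S2.1]{Behrens}, the EHP sequence maps to fiber sequences
\[
P_{2i}(S^{2m-1})\to\Omega P_{2i}(S^{2m})\to\Omega P_i(S^{4m-1}).
\]
Take $i=2^{n-1}$. The composite of $P$ with $S^{2m-1}\to P_{2^n}(S^{2m-1})$ then factors through
\[
\Omega^2S^{4m-1}\to\Omega^2P_{2^{n-1}}(S^{4m-1}).
\]
This last map is zero on $E^\wedge_*\Phi_n$, because the spectral sequence for $S^{4m-1}$ is concentrated in filtration $n$. On the other hand, $\Phi_nS^{2m-1}\to\Phi_nP_{2^n}(S^{2m-1})$ is an equivalence \cite{AM}. So $P$ induces zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:more}]
The lower bound in (i) follows from Theorem \ref{thm:main}(iv). For odd $p$, the $p$th power map of $\Omega^2S^{2m+1}$ factors $p$-locally through $S^{2m-1}$ \cite{CMN,Nei}. By induction, $p^m$ times the identity of $\Phi_nS^{2m+1}$ factors through a suspension of $\Phi_nS^1\simeq*$.

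For (ii), induct on $r$. By Theorem \ref{thm:main}(i), the connecting maps in the long exact sequences vanish for reasons of parity.
\end{proof}

\end{document}
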